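\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Kr}{\operatorname{Kr}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Tr}{\operatorname{Tr}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Stable curvature blowup in vacuum]
{Stable curvature blowup in four dimensional vacuum cosmological spacetimes}
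\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove stable curvature blowup for the four dimensional vacuum Einstein
equations, without symmetry or analyticity. On each closed $3$-manifold there
is a nonempty open set of smooth vacuum initial data whose developments
contain an incomplete timelike geodesic along which the Kretschmann scalar is
unbounded. The singular points that we find are type-I and have particle
horizons. On the $3$-torus, the nonflat Kasner solutions are limits of such
stably singular solutions. The proof follows suitably chosen observers through
any number of BKL bounces.
\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

By Hawking's singularity theorem, an expanding vacuum spacetime with a compact
Cauchy surface is geodesically incomplete in the past. The theorem gives no
information about curvature. A basic question is whether there is an open set
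of initial data for which the past incompleteness comes with a blowup of
curvature. We answer this question in four spacetime dimensions.

Under symmetry assumptions, curvature blowup is known in several cases. We
mention Ringstr\"om's work on Bianchi VIII and IX spacetimes \cite{R00} and on
Gowdy spacetimes \cite{R09}, along with the stability theorems for polarized
solutions in \cite{AF,FRS}. Without symmetry, stable blowup was proved by
Rodnianski and Speck in the presence of a scalar field \cite{RS}.
Fournodavlos, Rodnianski and Speck extended this to all subcritical Kasner
solutions, which includes vacuum solutions in spacetime dimension at least
eleven \cite{FRS}. There are large data and localized versions
\cite{BO,FG,OPR}. In these stability theorems the Kasner exponents converge as one
approaches the singularity.

In four dimensional vacuum, no Kasner solution is subcritical. Singularities
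with convergent exponents can be constructed \cite{FL}, but they satisfy an
extra integrability condition. For the linear instability of Kasner solutions,
see \cite{P}. Belinskii, Khalatnikov and Lifshitz (BKL) predicted that a generic solution instead
passes through a chaotic sequence of Kasner epochs, separated by bounces
\cite{BKL}. Numerics show that spatial spikes form as well \cite{AELU,BM}.
There are theorems about infinite sequences of bounces for homogeneous
solutions \cite{B,BD,LHWG}, and Li has treated a bounce in the inhomogeneous
Gowdy case \cite{Li}. We do not know of an earlier open set of smooth four
dimensional vacuum data that has been shown to form a curvature singularity of
big bang type. (The null boundaries inside rotating black holes \cite{DL,O}
are a different phenomenon.)

Lott studied the initial geometry of vacuum spacetimes without symmetry, under
the assumption of a type-I curvature bound $|\Rm| \le C t^{-2}$
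\cite{L20,L21}. He obtained results about causal pasts and Kasner-like
regions, and asked how widely his assumptions hold. Along the observers that
we construct, the type-I bound, the Kasner-like geometry and the particle
horizons are all consequences of a condition on the initial data.

To state the results, let $X$ be a closed connected $3$-manifold. Initial data
will mean a smooth solution $(h,K)$ of the vacuum constraint equations. As in
\cite{L20}, the sign of $K$ is such that expansion corresponds to
$H = \Tr K < 0$. The development of $(h,K)$ will mean its maximal globally
hyperbolic development \cite{CBG}. Put
$\Kr = R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}$.

\begin{definition} \label{def-sing}
Let $\gamma$ be a past-inextendible timelike curve of finite length, with
proper time $t$ measured from its past end. It is a {\em singular observer} if
\begin{enumerate}
\item The components of $\Rm$, in an orthonormal frame containing
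$\dot\gamma$, are $O(t^{-2})$ as $t \rightarrow 0$,
\item $\limsup_{t \rightarrow 0} t^4 \Kr(\gamma(t)) > 0$, and
\item $\Kr$ is unbounded along every past-inextendible causal curve in
$I^+(\gamma)$, and one of these curves is an incomplete timelike geodesic.
\end{enumerate}
Two singular observers are {\em independent} if, for small $t$, each lies
outside of the causal future of the other. Initial data are {\em singular} if
their development contains uncountably many pairwise independent singular
observers. They are {\em stably singular} if all initial data in some
$C^\infty$-neighborhood are singular.
\end{definition}

\begin{theorem} \label{thm1}
Every closed $3$-manifold admits stably singular vacuum initial data.
\end{theorem}

Theorem \ref{thm1} comes from a local criterion. It says that data are stably
singular if, somewhere, they are close enough to being pointwise Kasner and
the Kasner exponents vary from point to point.

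\begin{definition} \label{def-ak}
A sequence $(h_j,K_j)$ of initial data on $X$ is {\em asymptotically Kasner}
on a coordinate ball $B$ if there are positive functions $L = L_j$ and
$h_j$-orthonormal frames $\{e_i\}_{i=1}^3$ on $B$ so that, in $C^\infty(B)$,
\begin{enumerate}
\item The vector fields $Le_i$ and the functions $e_i(L)$ and
$L \langle \nabla_{e_i} e_l, e_p \rangle$ tend to zero, and
\item The matrices $- L K_j(e_i,e_l)$ tend to a limit $k_\infty$ with positive
trace.
\end{enumerate}
The {\em Kasner exponents} are the eigenvalues of $k_\infty/\Tr k_\infty$.
\end{definition}

\begin{theorem} \label{thm2}
Suppose that $(h_j,K_j)$ is asymptotically Kasner on $B$, and that the Kasner
exponents are not constant on $B$. Then for all large $j$, the data
$(h_j,K_j)$ are stably singular.
\end{theorem}

In Theorem \ref{thm2}, the perturbations only have to be small in
$C^{m+1}(B) \times C^m(B)$ for a certain finite $m$. They are unrestricted outside of $B$.

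One application is to the data of large constant mean curvature that come from
the conformal method. Let $h_0$ be a metric on $X$ and let $\sigma \not\equiv 0$
be a transverse traceless tensor. For each $\lambda > 0$ there is a unique
positive solution $\phi$ of
\begin{equation} \label{lich}
- 8 \triangle_{h_0} \phi + R_{h_0} \phi =
\lambda^2 \left( |\sigma|^2 \phi^{-7} - \tfrac23 \phi^5 \right),
\end{equation}
and $h = \phi^4 h_0$, $K = \lambda (\phi^{-2} \sigma - \frac13 h)$ are vacuum
data with $H = - \lambda$ \cite{I}.

\begin{corollary} \label{cor1}
Suppose that $|\sigma|^{-3} \det \sigma$ is not locally constant on the set
where $\sigma \neq 0$. Then for all large $\lambda$, these data are stably
singular.
\end{corollary}

Another application is to the known singularities with convergent exponents.
Although their asymptotics are expected to be unstable, the blowup of
curvature is stable.

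\begin{corollary} \label{cor2}
Suppose that a vacuum spacetime has a sequence of Cauchy surfaces whoseinduced data satisfy the hypotheses of Theorem \ref{thm2}. Then the data on
each of its spacelike Cauchy surfaces are stably singular. In particular, the
data of any nonflat diagonal Kasner solution on $T^3$ are a
$C^\infty$-limit of stably singular data.
\end{corollary}

We emphasize that these results describe a Cantor set of observers, and not
the whole singularity. Our observers follow the BKL map for as long as bounces
occur. We do not decide whether a given observer has finitely many bounces or
infinitely many; the proof covers both cases.

The idea of the proof is to choose the observer in the course of the
evolution. We follow the solution on a nested sequence of spatial balls, which
shrink exponentially fast, but much more slowly than the particle horizon. On
such a ball the normalized geometry is almost polynomial. There are two
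dangers. The ball could meet a spike, or the Kasner exponents could come close
to the flat values $(1,0,0)$, where the horizon stops shrinking. The second
danger is absent at points where the Kasner parameter $u$ has a continued fraction
with bounded entries. As long as $du \neq 0$, there are enough such points to
control the supremum of a polynomial. Hence one of them is away from the
spikes, and we center the next ball there.

We use several ideas from earlier work. Harmonic time is standard in the BKL
literature \cite{BKL,DHN}. Normalized frame variables, and the limit in which
the frame vanishes, are from \cite{UEWE}. A related symmetric hyperbolic
system is in \cite{FS}. The use of a high order energy whose growth rate is
independent of the order, followed by interpolation, is from \cite{FRS}; see
also \cite{Li}. Bounded continued fractions were used in the homogeneous case
by B\'eguin \cite{B}, and the choice of nested balls is in the spirit of
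Schmidt's game \cite{S}.

In Section \ref{sect2} we derive the equations and recall the Kasner map.
Section \ref{sect3} has the main step of the proof. In Section \ref{sect4} we
iterate it and prove the results stated above. Section \ref{sect5} lists some
questions.

\section{The Einstein flow in harmonic time} \label{sect2}

In Subsection \ref{subsect2.1} we write the vacuum equations as a symmetric
hyperbolic system. In Subsection \ref{subsect2.2} we isolate the equations
that hold along each worldline. Subsection \ref{subsect2.3} is about the
Kasner map.

\subsection{Normalized variables} \label{subsect2.1}

Suppose that we are given vacuum data on a ball, along with a positive function
$L$ and an orthonormal frame $\{e_i\}$. Let $\tau$ solve $\Box \tau = 0$,
with $\tau = 0$ on the initial surface and with derivative $L^{-1}$ along the
past unit normal. Thus {\em $\tau$ increases toward the past}. We transport the
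spatial coordinates along $\nabla \tau$, so that $g = - L^2 d\tau^2 + h(\tau)$.
Put $k = - LK$ and $\theta = \Tr k$. Then $\partial_\tau h = - 2k$, and the
frame stays orthonormal if we extend it by $\partial_\tau e_i = k_{ij} e_j$.
Latin indices refer to this frame, and repeated indices are summed. The
equation $\Box \tau = 0$ and the vacuum equations become
\begin{gather}
\partial_\tau \log L = - \theta, \qquad
\partial_\tau k_{ij} = L^2 \Ric_{ij} - L \nabla_i \nabla_j L, \label{adm} \\
L^2 R = |k|^2 - \theta^2, \qquad \nabla_i K_{ij} = \nabla_j H, \label{constr}
\end{gather}
where $\Ric$ and $R$ refer to $h$. Define $E_i$, $a_i$, $\omega_{ij}$ and $P$ by
\[
E_i = L e_i, \qquad a_i = E_i \log L, \qquad
L \langle \nabla_{e_i} e_j, e_l \rangle = \epsilon_{jlp} \, \omega_{ip},
\qquad P = \theta \Id - k.
\]
Put $U = (k, \omega, a)$. We write $E$ for the matrix of coordinate
components of the $E_i$'s, $\partial$ for the spatial coordinate derivatives, and
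$DU$ for $(E_i U)_{i=1}^3$.

There are two rescalings. Multiplying $L$ by a constant multiplies $U$ and $E$
by the same constant, and divides $\tau$ by it. A change of coordinates
$x = x_* + \rho y$ multiplies $E$ by $\rho^{-1}$, and does not change the values
of $U$ or $DU$.

\begin{lemma} \label{lem-sys}
There are universal symmetric matrices ${\mathsf B}_i$ and a universal
quadratic map $Q$ so that
\begin{equation} \label{sys}
\partial_\tau U = {\mathsf B}_i E_i U + Q(U), \qquad
\partial_\tau E_i = - P_{ij} E_j.
\end{equation}
\end{lemma}
\begin{proof}
The second equation follows from (\ref{adm}) and the definition of the frame.
Write $\simeq$ for equality modulo universal quadratic expressions in $U$. For
a matrix-valued function $Z$, put $(\curl Z)_{ij} = \epsilon_{ipq} E_p Z_{qj}$.
The structure equations give $L^2 (\Ric - \frac12 R h) \simeq \curl \omega$,
and we have $L \nabla_i \nabla_j L \simeq E_i a_j$. The first constraint gives
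$L^2 R \simeq 0$. The second one gives $E_i k_{ij} \simeq E_j \theta$, which is
equivalent to $\curl k \simeq (\curl k)^T$. Differentiating the Koszul formula
gives $\partial_\tau \omega \simeq - (\curl k)^T$. Finally,
\begin{equation} \label{aeq}
\partial_\tau a_j = - P_{jl} a_l - E_j \theta.
\end{equation}
Hence
\[
\partial_\tau k_{ij} \simeq (\curl \omega)_{ij} - E_i a_j, \qquad
\partial_\tau \omega \simeq - \curl k, \qquad
\partial_\tau a_j \simeq - E_i k_{ij}.
\]
Treating $k$ as a general $(3 \times 3)$-matrix, the pairing of the right-hand
sides with $U$ is
$E_p ( \epsilon_{ipq} k_{ij} \omega_{qj} - k_{pj} a_j )$. This gives the
symmetry.
\end{proof}

We only use (\ref{sys}) to estimate solutions of the Einstein equations, so
there is no issue of propagating constraints.

\subsection{Equations along a worldline} \label{subsect2.2}

Define a symmetric matrix $n$ and a vector $b$ by
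\[
[E_i, E_j] = \epsilon_{ijl} S_{lp} E_p, \qquad
S_{lp} = n_{lp} + \epsilon_{lpq} b_q.
\]
Then $U$ and $(P,n,a,b)$ are related by a universal linear isomorphism. Let
$\cof n$ be the cofactor matrix of $n$. Put
\[
{\mathcal E} = |a| + |b| + |DU|.
\]

\begin{lemma} \label{lem-ode}
With constants that only depend on a bound for $|U|$, we have
\begin{gather}
\partial_\tau P = (\Tr n) n - 2 n^2 + O({\mathcal E}), \qquad
\partial_\tau n = - kn - nk + O(|DU|), \label{ode} \\
\partial_\tau a = - Pa + O(|DU|), \qquad
\partial_\tau b = - Pb + O(|DU|), \label{decay1} \\
\partial_\tau \cof n = - P \cof n - (\cof n) P + O(|DU|), \label{decay2} \\
[P,n] = O({\mathcal E}), \qquad
\theta^2 - |k|^2 = O(|n|^2 + {\mathcal E}). \label{alg}
\end{gather}
\end{lemma}
\begin{proof}
Differentiating the definition of $S$ and using (\ref{sys}) gives
\[
\partial_\tau S = - (\Tr P) S + PS + SP - \curl P = - kS - Sk - \curl P.
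\]
The symmetric and antisymmetric parts are the equations for $n$ and $b$. The
equation for $a$ is (\ref{aeq}). The derivative of $\cof$ at $n$, in the
direction $kn + nk$, is $P \cof n + (\cof n) P$. This gives (\ref{decay2}).

After multiplication by $L^2$, the terms involving $\Ric$ and
$\nabla K$ are quadratic in $U$ plus linear in $DU$. Up to $O({\mathcal E})$, they
are therefore given by the formulas for a unimodular Lie group with structure
matrix $n$ \cite{M}. These say that
\[
L^2 \Ric = 2n^2 - (\Tr n) n - \left( |n|^2 - \tfrac12 (\Tr n)^2 \right) \Id
+ O({\mathcal E}),
\]
and that the momentum constraint is $[k,n] = O({\mathcal E})$. Also
$L \nabla^2 L = O({\mathcal E})$. The remaining claims now follow from (\ref{adm})
and (\ref{constr}).
\end{proof}

The point of (\ref{decay1}) and (\ref{decay2}) is that $a$, $b$ and $\cof n$
decay along with $E$, as long as $P$ is positive definite. This remains true
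during a bounce, when $n$ is not small.

\subsection{The Kasner map} \label{subsect2.3}

Suppose that $P$ is positive definite, with eigenvalues
$z_1^2 \ge z_2^2 \ge z_3^2$, where $z_i > 0$. Put $u(P) = z_2/z_3$. This is a
smooth function of $P$ where the eigenvalues are simple. We have
\begin{equation} \label{heron}
\theta^2 - |k|^2 = \tfrac12 (z_1+z_2+z_3)(z_1+z_2-z_3)(z_1-z_2+z_3)(z_2+z_3-z_1).
\end{equation}
Thus the Kasner relation $\theta^2 = |k|^2$ says that $z_1 = z_2 + z_3$. In
that case, in a suitable frame,
\begin{equation} \label{kasner}
P = z_3^2 \diag \left( (u+1)^2, u^2, 1 \right), \qquad
k = z_3^2 \diag \left( -u, u+1, u^2+u \right).
\end{equation}
The Kasner map is $f(u) = u-1$ for $u > 2$, and $f(u) = (u-1)^{-1}$ for $1 < u < 2$.

For an integer $N \ge 2$, let ${\mathcal C}_N$ be the set of infinite
continued fractions $[a_0; a_1, a_2, \ldots]$ with $1 \le a_i \le N$ for all
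$i$. It is a compact subset of $(1 + \frac{1}{N+1}, N+1) - \{2\}$. We have
$f({\mathcal C}_N) \subset {\mathcal C}_N$ and $|f'| \ge 1$. The union of the
${\mathcal C}_N$'s is dense in $(1,\infty)$. Let ${\mathcal K}_N$ be the compact
set of symmetric matrices with eigenvalues $(u+1)^2$, $u^2$ and $1$, where
$u \in {\mathcal C}_N$.

\begin{lemma} \label{lem-cantor}
Given $N$ and $m$, there is some $c > 0$ with the following property. If
$u_* \in {\mathcal C}_N$ and $0 < r \le 1$ then $[u_* - r, u_* + r]$ contains $m$
points of ${\mathcal C}_N$ whose mutual distances are at least $cr$.
\end{lemma}
\begin{proof}
The elements of ${\mathcal C}_N$ whose first $j$ entries agree with those of
$u_*$ form the image of ${\mathcal C}_N$ under a M\"obius map. On $[1,N+1]$, the
absolute value of its derivative is $(q_j v + q_{j-1})^{-2}$, which is
comparable to $q_j^{-2}$. Here $q_1 = 1$, $q_j \rightarrow \infty$ and
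$q_j \le q_{j+1} \le (N+1) q_j$. Take the first $j$ for which the image lies in
$[u_* - r, u_* + r]$, and take the images of $m$ fixed points of
${\mathcal C}_N$.
\end{proof}

\section{The induction step} \label{sect3}

In Subsection \ref{subsect3.1} we define a class of almost Kasner data on a
ball, and state that it reproduces itself with better bounds. The rest of the
section is the proof. In Subsection \ref{subsect3.2} we choose a smaller ball.
In Subsection \ref{subsect3.3} we write down an approximate solution on it,
and in Subsection \ref{subsect3.4} we show that the true solution stays
nearby. Subsection \ref{subsect3.5} closes the induction.

\subsection{Statement} \label{subsect3.1}

Fix $N \ge 2$ and put $c_0 = \frac12 (N+1)^{-2}$. The approximate solutions
$\overline{U}$ of Subsection \ref{subsect3.3} will satisfy
$|\overline{U}| \le R_0 - 1$, where $R_0$ only depends on $N$. Let $A \ge 1$ be
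the constant in (\ref{energy1}), (\ref{energy2}) and (\ref{gronwall}) below. It
only depends on $R_0$. In particular, {\em it does not depend on the Sobolev
order $m$}. Put
\begin{equation} \label{constants}
\Lambda = 16(A+1), \qquad \beta = \frac{c_0}{2\Lambda}, \qquad
\epsilon = \frac{\beta}{20},
\end{equation}
and then fix an integer $m$ with
\begin{equation} \label{m}
\epsilon (m-3) \ge 6A + 2\Lambda.
\end{equation}
From now on, $C$ and the constants in $O(\cdot)$ can depend on $N$ and $m$.
They never depend on the parameter $T$ below, which is taken to be large in
terms of them. Put
\[
\rho = e^{-\epsilon T}, \qquad T' = (1+\beta) T.
\]
Sobolev norms are taken with respect to the coordinates in use. Let $B$ be the
closed unit ball in $\R^3$.

\begin{definition} \label{def-state}
A {\em $T$-state} consists of smooth vacuum data on $B$, a positive function
$L$ and an orthonormal frame, with the following properties.
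\begin{itemize}
\item[(S1)] $\|E\|_{H^m} + \|\partial^m U\|_{L^2} +
\sup \left( |a| + |b| + |\cof n| \right) \le e^{-\Lambda T}$.
\item[(S2)] $|n| \le e^{-T}$, and $|P - P_*| \le T^{-1}$ for some constant matrix
$P_* \in {\mathcal K}_N$.
\item[(S3)] There is some $\xi \in \R^3$, with $e^{-T/10} \le |\xi| \le 1$, so
that the function $u = u(P)$ satisfies
\[
|\partial u - \xi| \le \left( \tfrac{1}{10} - \tfrac{1}{T} \right) |\xi|,
\qquad \dist(u(0), {\mathcal C}_N) \le \tfrac{1}{100} |\xi|.
\]
\end{itemize}
\end{definition}

\begin{proposition} \label{prop-step}
There is some $T_0 = T_0(N)$ so that for any $T$-state with $T \ge T_0$, there
are two points of $\frac12 B$, at distance at least $3\rho$, with the following
properties. Let $x_*$ be either one, and put $y = (x - x_*)/\rho$.
\begin{enumerate}
\item The solution exists and is smooth on the truncated cone
\[
{\mathcal D} = \left\{ (\tau,y) \: : \: 0 \le \tau \le 3T, \:
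|y| \le 1 - \tfrac{\tau}{6T} \right\}.
\]
There it satisfies $|U| \le R_0$, $P \ge c_0 \Id$ and $|E| + |DU| \le e^{-T}$.
\item There are $\Delta \in \{T, 3T\}$ and $\lambda \in [C^{-1}, C]$ so that
the data on $\{\tau = \Delta, |y| \le \rho\}$, with the coordinates $y/\rho$
and with $L$ replaced by $\lambda L$, form a $T'$-state.
\end{enumerate}
\end{proposition}

\subsection{Choice of the center} \label{subsect3.2}

The next lemma moves us away from the places where $n$ is much smaller than its
supremum. These are the places where spikes could form.

\begin{lemma} \label{lem-center}
There are two points $x_* \in \frac12 B$, at distance at least $3\rho$, so that
$u(x_*) \in {\mathcal C}_N$ and one of the following holds.
\begin{itemize}
\item[(I)] $|n| \le e^{-\Lambda T/4}$ on $B$.
\item[(II)] $|n(x_*)| \ge C^{-1} e^{-\Lambda T/4}$, and
$|\partial n| \le C |n(x_*)|$ on $B$.
\end{itemize}
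\end{lemma}
\begin{proof}
Consider the solid cylinder formed by the segments
\[
\left\{ v + s \, \xi/|\xi| \: : \: |s| \le \tfrac13 \right\}, \qquad
v \perp \xi, \quad |v| \le \tfrac{1}{10}.
\]
Let $Z$ be the set of points in the cylinder where $u \in {\mathcal C}_N$.
Choose $u_* \in {\mathcal C}_N$ with $|u(0) - u_*| \le |\xi|/100$. By (S3), we
have $|u(v) - u_*| \le |\xi|/50$, and the derivative of $u$ along each segment
lies between $0.9 |\xi|$ and $1.1 |\xi|$. Hence the image of each segment
contains $[u_* - |\xi|/4, u_* + |\xi|/4]$. By Lemma \ref{lem-cantor}, each segment
contains $m$ points of $Z$ with mutual distances at least $C^{-1}$. Lagrange
interpolation on the segments, along with the equivalence of norms on a finite
dimensional space, gives
\begin{equation} \label{norming}
\|q\|_{C^1(B)} \le C \max_Z |q|
\end{equation}
for all polynomials $q$ of degree less than $m$.

By (S1) and the Poincar\'e and Sobolev inequalities, there is such a
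matrix-valued polynomial with $\|n - q\|_{C^1(B)} \le C e^{-\Lambda T}$. Let
$x_*$ maximize $|n|$ on $Z$. Then (\ref{norming}) gives
\[
\|n\|_{C^1(B)} \le C \left( |n(x_*)| + e^{-\Lambda T} \right).
\]
If (I) fails then this implies (II).

To get the second point, move from $x_*$ by $3\rho$ in a direction orthogonal to
$\xi$. By (S3), we can restore the value of $u$ by moving at most $\rho$
parallel to $\xi$. In case (II), this changes $|n|$ by a factor $1 + O(\rho)$.
\end{proof}

Fix one of the two points. For the rest of this section we use the coordinates
$y$. At $\tau = 0$, on $\{|y| \le 1\}$, we have
\begin{equation} \label{initial}
\begin{gathered}
\|U\|_{H^m} \le C, \qquad |U(y) - U(0)| \le C\rho, \qquad
{\mathcal E} \le C e^{-\Lambda T}, \\
\|E\|_{H^m} \le e^{-\Lambda T/2}, \qquad |E| \le C \rho^{-1} e^{-\Lambda T}.
\end{gathered}
\end{equation}
In case (II) we also have
\begin{equation} \label{relative}
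|n(y) - n(0)| \le C \rho \, |n(0)|.
\end{equation}

\subsection{The approximate solution} \label{subsect3.3}

For each $y$, we define a solution $(\overline{P}, \overline{n})$ of the ODE
that is obtained from (\ref{ode}) by dropping the error terms. Let
$\overline{U}(\tau,y)$ correspond to $(\overline{P}, \overline{n}, 0, 0)$.

In case (I), put $\overline{n} = 0$ and $\overline{P}(\tau,y) = P(0,y)$.

In case (II), let $\nu = \nu(y)$ be the eigenvalue of $n(0,y)$ with the largest
absolute value. It satisfies $C^{-1} e^{-\Lambda T/4} \le |\nu| \le e^{-T}$. By
the bound on $\cof n$, the other two eigenvalues are
$O(e^{-\Lambda T}/|\nu|)$. Hence $\nu$ is simple. Let $\Pi$ be the corresponding
rank one projection. From (\ref{alg}), at $\tau = 0$ we have
\[
[P, \Pi] = O(e^{-\Lambda T}/\nu^2) = O(e^{-\Lambda T/2}).
\]
Put $\overline{n}(0) = \nu \Pi$ and
$\overline{P}(0) = \Pi P \Pi + (\Id - \Pi) P (\Id - \Pi)$. Let $\kappa$ be the
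eigenvalue of $\overline{k}(0) = \frac12 (\Tr \overline{P}(0)) \Id - \overline{P}(0)$
on the image of $\Pi$. By (S2) and (\ref{kasner}), it is within $O(T^{-1})$ of
$-u$, $u+1$ or $u^2+u$. In particular, $|\kappa| \ge 1$. Define $\mu \ge 2$ and $s$ by
\[
\mu = \sqrt{4\kappa^2 + \nu^2}, \qquad \sinh s = \frac{2\kappa}{|\nu|}.
\]
Then $\mu \tanh s = 2\kappa$ and $\mu \sech s = |\nu|$. The solution of the ODE
is the Bianchi II solution
\begin{equation} \label{taub}
\overline{n}(\tau) = \frac{\nu}{|\nu|} \, \mu \sech(\mu\tau + s) \, \Pi, \qquad
\overline{P}(\tau) = \overline{P}(0) -
\left( \mu \tanh(\mu\tau + s) - 2\kappa \right) \Pi.
\end{equation}
Indeed, the eigenvalue of $\overline{k}(\tau)$ on the image of $\Pi$ is
$\frac{\mu}{2} \tanh(\mu\tau+s)$, and one checks that
$\partial_\tau \overline{P} = - \overline{n}^2$ and
$\partial_\tau \overline{n} = - \overline{k}\overline{n} - \overline{n}\overline{k}$.
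In either case,
\begin{equation} \label{start}
|U - \overline{U}| \le C e^{-\Lambda T/4} \quad \text{at } \tau = 0.
\end{equation}

\begin{lemma} \label{lem-model}
For $0 \le \tau \le 3T$ and $|y| \le 1$, we have $|\overline{U}| \le R_0 - 1$,
where $R_0$ only depends on $N$. Also
\begin{equation} \label{model}
\overline{P} \ge \tfrac32 c_0 \Id, \qquad
|\overline{U}(\tau,y) - \overline{U}(\tau,0)| \le C T \rho.
\end{equation}
There are $\Delta \in \{T, 3T\}$ and $\varphi \in \{\Id, f\}$, both independent
of $y$, so that $|\overline{n}(\Delta,y)| \le C e^{-2T}$ and the eigenvalues of
$\overline{P}(\Delta,y)$ are within $O(e^{-T})$ of
\begin{equation} \label{neweig}
\zeta (u'+1)^2, \quad \zeta (u')^2, \quad \zeta.
\end{equation}
Here $u' = \varphi(u(0,y))$ and $\zeta = \zeta(y) \in [C^{-1}, C]$.
\end{lemma}
\begin{proof}
By (\ref{alg}) and (\ref{heron}), the eigenvalues of $\overline{P}(0,y)$ are
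within $O(e^{-T})$ of those in (\ref{kasner}), with $u = u(0,y)$ and
$z_3 = 1 + O(T^{-1})$. This proves the lemma in case (I), with $\Delta = T$ and
$\varphi = \Id$.

In case (II), the bound on $|\overline{U}|$ is clear from (\ref{taub}). We have
$\mu = 2|\kappa| + O(e^{-2T})$. If $\kappa > 0$ then $s > 0$, and $\overline{P}$
only changes by $O(e^{-2T})$. If $\kappa < 0$ then
$\kappa = - z_3^2 u + O(e^{-T})$, and $\Pi$ corresponds to the largest
eigenvalue of $\overline{P}(0)$. This eigenvalue is decreasing in $\tau$. Up to
$O(e^{-T})$, it starts at $z_3^2 (u+1)^2$ and its limit as
$\tau \rightarrow \infty$ is
\[
z_3^2 (u+1)^2 + 4\kappa = z_3^2 (u-1)^2.
\]
The other two eigenvalues are constant. As
$\dist(u, {\mathcal C}_N) = O(\rho)$, this gives the lower bound on $\overline{P}$.

By (\ref{initial}) and (\ref{relative}), the quantities $\Pi$, $\overline{P}(0)$,
$\kappa$ and $\log |\nu|$ vary by $O(\rho)$ as functions of $y$, and $\nu$ has a
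fixed sign. Since $ds = 2 \mu^{-1} (d\kappa - \kappa \, d \log |\nu|)$, the same
bound holds for the variations of $\mu$ and $s$. Hence $\mu\tau + s$ varies by
$O(T\rho)$. This proves (\ref{model}).

Since $\mu \ge 2$, we can choose $\Delta \in \{T, 3T\}$ so that
$|\mu\Delta + s| \ge 2T$ at $y = 0$. Then for all $y$, the number $\mu\Delta + s$
has the same sign and has absolute value at least $2T-1$. This gives the bound
on $\overline{n}(\Delta)$. If the sign is that of $\kappa$ then
$\overline{P}(\Delta) = \overline{P}(0) + O(e^{-2T})$, and we take
$\varphi = \Id$. Otherwise $\kappa < 0 < \mu\Delta + s$, and a bounce has
occurred. The eigenvalues of $\overline{P}(\Delta)$ are then within
$O(e^{-T})$ of $z_3^2 u^2$, $z_3^2$ and $z_3^2 (u-1)^2$. After reordering, this
is (\ref{neweig}) with $\varphi = f$.
\end{proof}

\subsection{Estimates for the solution} \label{subsect3.4}

Let $B_\tau$ be the time-$\tau$ slice of ${\mathcal D}$. It is a ball whose radius
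lies in $[\frac12, 1]$. Put
\[
F(\tau) = 1 + \|U\|_{H^m(B_\tau)}, \qquad G(\tau) = \|E\|_{H^m(B_\tau)}.
\]

\begin{lemma} \label{lem-evol}
The solution exists on ${\mathcal D}$ and satisfies
\begin{gather}
|U - \overline{U}| \le e^{-3T}, \qquad F \le C e^{3AT}, \qquad G \le e^{-2T},
\qquad \|U\|_{C^2(B_\tau)} \le C \rho^{-1}, \label{est1} \\
|E| + |DU| + |a| + |b| + |\cof n| \le
C T \rho^{-2} e^{-\Lambda T - c_0 \tau}. \label{est2}
\end{gather}
\end{lemma}
\begin{proof}
Suppose that the solution exists on ${\mathcal D} \cap \{\tau < \tau_1\}$ and
satisfies
\begin{equation} \label{boot}
|U - \overline{U}| \le e^{-2T}, \qquad G \le e^{-T}.
\end{equation}
We will prove (\ref{est1}) and (\ref{est2}) on this region.

By Lemma \ref{lem-model}, we have $|U| \le R_0$ and $P \ge c_0 \Id$. Also
$V = U - U(\tau,0)$ satisfies $|V| \le CT\rho$. From (\ref{sys}) and
(\ref{initial}),
\begin{equation} \label{Edecay}
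|E| \le C \rho^{-1} e^{-\Lambda T - c_0 \tau}.
\end{equation}

Apply $\partial^\alpha$ to the first equation in (\ref{sys}), where
$|\alpha| \le m$. Pair with $\partial^\alpha U$ and integrate over $B_\tau$. By
(\ref{Edecay}), the ball shrinks faster than the characteristic speeds, so the
boundary term is nonpositive. The terms coming from integration by parts and
from the commutator $[\partial^\alpha, E_i]$ are bounded by $CGF^2$, since
$H^{m-1}$ is an algebra. For the nonlinear term, write
\[
Q(U) = Q(U(\tau,0)) + dQ_{U(\tau,0)}(V) + Q(V).
\]
The first term is spatially constant and the second term has spatially constant
coefficients. Hence their $H^m$-norms are bounded by $F$ times a constant that
only depends on $R_0$. By the Moser inequality,
$\|Q(V)\|_{H^m} \le C \sup |V| \cdot \|V\|_{H^m}$. The terms whose constants depend on
$m$ thus come with a factor of $G$ or $\sup |V|$, and for large $T$ we obtain
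\begin{equation} \label{energy1}
\frac{dF}{d\tau} \le A F.
\end{equation}
Applying the same splitting to $P$ in the equation for $E$ gives
\begin{equation} \label{energy2}
\frac{dG}{d\tau} \le A G + C F \sup |E|.
\end{equation}
Hence $F \le C e^{A\tau}$ and
$G \le C T e^{3AT - \Lambda T/2} \le e^{-2T}$.

Since $H^m \subset C^{m-2}$, interpolation and (\ref{m}) give
\[
\|U\|_{C^2(B_\tau)} \le C F^{2/(m-2)} \le C \rho^{-1}.
\]
With (\ref{Edecay}), this shows that
$|DU| \le C \rho^{-2} e^{-\Lambda T - c_0 \tau}$. Now integrate (\ref{decay1}) and
(\ref{decay2}) along the lines of constant $y$, using (S1) and
$P \ge c_0 \Id$. This proves (\ref{est2}).

In particular, ${\mathcal E} \le e^{-\Lambda T/2}$. The vector field of the ODE
has a Lipschitz constant on $\{|U| \le R_0\}$ that only depends on $R_0$. From
(\ref{ode}), (\ref{start}) and Gronwall's inequality,
\begin{equation} \label{gronwall}
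|U - \overline{U}| \le C e^{A\tau} e^{-\Lambda T/4} \le e^{-3T}.
\end{equation}
Thus (\ref{est1}) holds, and (\ref{boot}) is strictly improved.

It remains to continue the solution. As $U$ and $E$ are bounded in $C^1$, the
higher order energy estimates for (\ref{sys}) are linear in the highest norm.
Hence $U$ and $E$ extend smoothly to $\tau = \tau_1$. By (\ref{adm}) and
(\ref{sys}), so does $L$, with $L > 0$ and $E$ invertible. We obtain smooth
vacuum data on the closed ball $B_{\tau_1}$. The local existence theorem
\cite{R09b}, applied to the reduced equations after extending their data
arbitrarily beyond the ball, gives a vacuum solution for a short time in the
domain of dependence of $B_{\tau_1}$. We can solve $\Box \tau = 0$ there. A causal curve has
coordinate speed at most $|E|$, so the side of ${\mathcal D}$ is spacelike. Hence the solution
continues in ${\mathcal D}$ beyond $\tau_1$, if $\tau_1 < 3T$. The same argument
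starts the solution at $\tau = 0$, where (\ref{boot}) holds strictly. The lemma
follows by continuity.
\end{proof}

This proves part (1) of Proposition \ref{prop-step}.

\subsection{The new state} \label{subsect3.5}

Take $\Delta$ and $\varphi$ from Lemma \ref{lem-model}. Let $\lambda^{-1}$ be the
smallest eigenvalue of $P(\Delta,0)$. Then $\lambda \in [C^{-1}, C]$. Put
$z = y/\rho$ and replace $L$ by $\lambda L$. We verify (S1)--(S3), with parameter
$T'$, on $\{\tau = \Delta, |z| \le 1\}$. Note that $T' \le \frac32 T$.

\medskip
\noindent {\em Proof of (S1).} By (\ref{est2}), the quantities $|a|$, $|b|$,
$|\cof n|$ and the new $|E|$ are at most
\[
C T \rho^{-3} e^{-\Lambda T - c_0 T}.
\]
This is $o(e^{-\Lambda T'})$, because $\Lambda\beta + 3\epsilon < c_0$. By
(\ref{est1}), the derivatives of order $m$ with respect to $z$ satisfy
\[
\|\partial^m U\|_{L^2} + \|\partial^m E\|_{L^2} \le
C \rho^{m - 5/2} e^{3AT} \le C e^{-2\Lambda T},
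\]
using (\ref{m}). As
$\|E\|_{H^m} \le C (\sup |E| + \|\partial^m E\|_{L^2})$, this proves (S1).

\medskip
\noindent {\em Proof of (S2).} By Lemmas \ref{lem-model} and \ref{lem-evol}, we
have $|n| \le C e^{-2T} \le e^{-T'}$. Put $u_* = u(0,0) \in {\mathcal C}_N$. Then
$\varphi(u_*) \in {\mathcal C}_N$, so by (\ref{neweig}) the new value of $P$ at
$z = 0$ is within $O(e^{-T})$ of ${\mathcal K}_N$. It varies by $O(T\rho)$ over the
ball. This proves (S2).

\medskip
\noindent {\em Proof of (S3).} For $|y| \le \frac12$, put
\[
w(y) = u(\Delta,y) - \varphi(u(0,y)).
\]
By (\ref{neweig}) and (\ref{est1}), we have $|w| \le C e^{-T}$. The eigenvalues of
$P$ are uniformly separated at times $0$ and $\Delta$, so (\ref{est1}) also gives
$\|w\|_{C^2} \le C\rho^{-2}$. By interpolation,
\[
|\partial_y w| \le C \rho^{-1} e^{-T/2} \le e^{-T/3}.
\]
Put $\xi' = \rho^2 \varphi'(u_*) \xi$. Since $1 \le |\varphi'(u_*)| \le C$ and
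$2\epsilon = \beta/10$, we have
\[
e^{-T'/10} \le |\xi'| \le 1.
\]
Next, $\varphi'(u(0,y)) = \varphi'(u_*)(1 + O(\rho))$. Using (S3) for the old
state, and $x = x_* + \rho^2 z$, we find
\[
|\partial_z u(\Delta, \cdot) - \xi'| \le
\left( \tfrac{1}{10} - \tfrac1T + C\rho \right) |\xi'| + e^{-T/3} \le
\left( \tfrac{1}{10} - \tfrac1T + C\rho + e^{-T/6} \right) |\xi'|.
\]
For large $T$, the last factor is less than $\frac{1}{10} - \frac{1}{T'}$. Finally,
\[
\dist(u(\Delta,0), {\mathcal C}_N) \le |w(0)| \le C e^{-T} \le
\tfrac{1}{100} |\xi'|.
\]
This completes the proof of Proposition \ref{prop-step}. \qed

\section{Singular observers} \label{sect4}

In Subsection \ref{subsect4.1} we iterate Proposition \ref{prop-step} and prove
Theorem \ref{thm2}. In Subsection \ref{subsect4.2} we prove Corollary \ref{cor1}
and Theorem \ref{thm1}. Subsection \ref{subsect4.3} has the proof of Corollary
\ref{cor2}.

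\subsection{Iteration} \label{subsect4.1}

\begin{proposition} \label{prop-iter}
Suppose that the restriction of $(h,K)$ to some coordinate ball is a $T$-state,
for some choice of $L$ and of the frame. If $T$ is sufficiently large, in terms
of $N$, then $(h,K)$ is singular.
\end{proposition}
\begin{proof}
Apply Proposition \ref{prop-step} repeatedly, with $T_j = (1+\beta)^j T$,
keeping both choices of $x_*$ at each step. Cut off each cone at its time
$\Delta$. We obtain a binary tree of truncated cones. The two successors of a
cone have disjoint bases, which lie in its top face. As all of the rescalings
are affine, the cones are subsets of the original $(\tau,x)$-space. The metrics
fit together smoothly, since the equations determine all $\tau$-derivatives
from the data on a slice. The cones have spacelike sides. Hence the interior of their
union is a globally hyperbolic past development of part of the initial ball.
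By \cite{CBG}, it embeds in the development of $(h,K)$.

Fix a branch $\{{\mathcal D}_j\}_{j=0}^\infty$ of the tree. The bases of the
${\mathcal D}_j$'s project to nested balls that shrink to a point $x_\infty$. Let
$\gamma$ be the timelike curve $\{x = x_\infty\}$. There are uncountably many
branches.

In ${\mathcal D}_j$, a causal curve has coordinate speed at most $e^{-T_j}$. It
follows that a future-directed causal curve starting on $\gamma$ stays in the
parts $\{|y| \le \frac14\}$ of the cones ${\mathcal D}_j$, until it reaches $X$.
Two different branches are eventually disjoint. Hence the corresponding curves
are independent.

On ${\mathcal D}_j$, we have $c_0 \le \theta \le C$ and
$\partial_\tau \log L = - \theta$. The height of ${\mathcal D}_j$ is at least $T_j$,
and the normalization of $L$ changes by a bounded factor from one cone to the
next. Therefore $\sup_{{\mathcal D}_j} L$ decays at least geometrically in $j$,
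and the causal curves in $\bigcup_j {\mathcal D}_j$ have uniformly bounded
length. For the same reason, the proper time $t$ along $\gamma$ satisfies
\begin{equation} \label{proper}
C^{-1} L \le t \le C L.
\end{equation}

The spacetime curvature is determined by its electric and magnetic parts
${\mathsf W}_e$ and ${\mathsf W}_m$, and
$\Kr = 8 (|{\mathsf W}_e|^2 - |{\mathsf W}_m|^2)$. As $\theta k - k^2 = kP$, the
Gauss and Codazzi equations give
\[
L^2 {\mathsf W}_e = kP + O(|n| + {\mathcal E}), \qquad
L^2 {\mathsf W}_m = O(|n| + {\mathcal E}).
\]
Hence $|\Rm| \le C L^{-2}$ on all of the cones. On the base of
${\mathcal D}_j$, the error terms are $O(e^{-T_j})$, while $|kP| \ge 1$ by
(\ref{kasner}). Thus
\begin{equation} \label{blowup}
\Kr \ge L^{-4} \quad \text{on the base of } {\mathcal D}_j.
\end{equation}
With (\ref{proper}), this proves properties (1) and (2) of Definition
\ref{def-sing}. It also shows that $\gamma$ is past-inextendible.

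A past-inextendible causal curve in $I^+(\gamma)$ eventually lies in the parts
$\{|y| \le \frac14\}$ of the cones. It cannot stay in a finite union of these
compact sets. Hence it meets the base of ${\mathcal D}_j$ for all large $j$. By
(\ref{blowup}), $\Kr$ is unbounded along it. Finally, take a sequence of points
that goes to the past end of $\gamma$, and join each one to $X$ by a maximizing
timelike geodesic. These geodesics are normal to $X$. A subsequence converges
to a past-inextendible timelike geodesic in $\overline{I^+(\gamma)}$. Being timelike and
past-inextendible, it lies in $I^+(\gamma)$, and so it has finite length. This
proves property (3).
\end{proof}

\begin{remark} \label{rem-bkl}
The proof also describes the geometry along $\gamma$. In ${\mathcal D}_j$, the
normalized variables are within $e^{-3T_j}$ of a Kasner solution or of the
Bianchi II solution (\ref{taub}). Let $u_j$ be the value of $u$ where $\gamma$
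meets the base of ${\mathcal D}_j$. Then $\dist(u_j, {\mathcal C}_N) \rightarrow 0$,
and up to an error $O(e^{-T_j})$, the number $u_{j+1}$ is either $u_j$ or
$f(u_j)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Definition \ref{def-ak}, we have $E \rightarrow 0$ and
$U \rightarrow (k_\infty, 0, 0)$ in $C^\infty(B)$. By (\ref{alg}), the limit
satisfies the Kasner relation. The function $\det (k_\infty/\Tr k_\infty)$ takes
values in $[-\frac{4}{27}, 0]$ and determines the Kasner exponents. Hence its
differential is nonzero at some interior point. There its value lies in
$(-\frac{4}{27}, 0)$. Near this point, $k_\infty$ has the form (\ref{kasner}) with
$1 < u < \infty$, and the function equals
\[
- \frac{u^2 (u+1)^2}{(u^2+u+1)^3}.
\]
Thus $du \neq 0$ there. By density, we can find a nearby point $x_0$ and some $N$ so that
$u(x_0) \in {\mathcal C}_N$ and $du(x_0) \neq 0$. Multiply $L$ by a constant so
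that the limiting matrix $P(x_0)$ lies in ${\mathcal K}_N$.

Let $T$ be large. Rescale the ball of radius $r = e^{-T/20}$ around $x_0$ to
unit size, and put $\xi = r \, \partial u(x_0)$. The limiting fields then satisfy
\[
E = 0, \quad n = 0, \quad a = b = 0, \quad P - P(x_0) = O(r), \quad
\partial u - \xi = O(r^2), \quad \partial^m U = O(r^m),
\]
with constants that depend on $k_\infty$ but not on $T$. As $m > 20\Lambda$, conditions
(S1)--(S3) hold with strict inequalities if $T$ is large. Fix such a $T$ for
which Proposition \ref{prop-iter} applies. The strict inequalities are open
conditions on $(U,E) \in H^m$. Hence they hold for $(h_j,K_j)$, when $j$ is
large. They also hold for all data that are close to $(h_j,K_j)$ in
$C^{m+1}(B) \times C^m(B)$, if we keep the same $L$ and adjust the frame by the
Gram--Schmidt process. The theorem follows from Proposition \ref{prop-iter}.
\end{proof}

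\subsection{Large mean curvature} \label{subsect4.2}

\begin{proof}[Proof of Corollary \ref{cor1}]
Choose a closed coordinate ball $B$ on which $\sigma \neq 0$, so that
$|\sigma|^{-3} \det \sigma$ is not constant on $\frac14 B$. Put
$\phi_0 = (\frac32 |\sigma|^2)^{1/12}$. We claim that $\phi \rightarrow \phi_0$ in
$C^\infty(\frac14 B)$ as $\lambda \rightarrow \infty$.

Write (\ref{lich}) as
\[
\lambda^{-2} (- 8 \triangle + R_{h_0}) \phi + \Psi(x,\phi) = 0, \qquad
\Psi = \tfrac23 \phi^5 - |\sigma|^2 \phi^{-7}.
\]
In this proof, constants can depend on $h_0$ and $\sigma$. By the maximum principle on $X$, the function $\phi$ is bounded above uniformly for
$\lambda \ge 1$. We have $\Psi(x,\phi_0) = 0$, and there is some $c > 0$ so that
$\partial_\phi \Psi \ge 2c$ for all $x \in B$ and $\phi > 0$. Given $l$, we can
therefore solve recursively for
$\phi^{(l)} = \sum_{i < l} \lambda^{-2i} \phi_i$ so that the equation holds on $B$
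up to an error that is $O(\lambda^{-2l})$ in each $C^p$-norm. For large
$\lambda$, the bounded function $w = \phi - \phi^{(l)}$ satisfies
\[
- 8 \lambda^{-2} \triangle w + q w = O(\lambda^{-2l}), \qquad q \ge c.
\]
If $\eta > 0$ is small then a multiple of
$\lambda^{-2l} + e^{\eta\lambda(|x|^2-1)}$ is a barrier for $\pm w$. Hence
$w = O(\lambda^{-2l})$ on $\frac12 B$. Interior elliptic estimates on balls of radius
$\lambda^{-1}$ now give $\|w\|_{C^p(\frac14 B)} = O(\lambda^{p-2l})$. As $l$ is
arbitrary, the claim follows.

Take $L = \lambda^{-1}$, and let $\{e_i\}$ be $\phi^{-2}$ times a fixed
$h_0$-orthonormal frame. Then condition (1) of Definition \ref{def-ak} holds as $\lambda \rightarrow \infty$, and
\[
k = \tfrac13 \Id - \phi^{-6} \sigma \longrightarrow
k_\infty = \tfrac13 \Id - \sqrt{\tfrac23} \, \frac{\sigma}{|\sigma|}.
\]
By assumption, the eigenvalues of $k_\infty$ are not constant on $\frac14 B$. We can apply
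Theorem \ref{thm2} to any sequence $\lambda_j \rightarrow \infty$, which proves the
corollary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose a metric $h_0$ on $X$ that is Euclidean on some ball. On this ball, the
tensor $\diag(2, -1+x_1, -1-x_1)$ is transverse traceless, and its value of
$|\sigma|^{-3} \det \sigma$ is not constant near the origin. On a Euclidean ball,
the transverse traceless tensors are exactly the linearized Cotton--York tensors
of symmetric $2$-tensors \cite{Be}. Cutting off such a potential gives a
compactly supported transverse traceless tensor $\sigma$ that agrees with the
given one near the origin. Extend it by zero to $X$ and apply Corollary
\ref{cor1}.
\end{proof}

\subsection{Perturbations of Kasner solutions} \label{subsect4.3}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Theorem \ref{thm2}, one of the given Cauchy surfaces carries stably singular
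data. By Cauchy stability \cite{R09b}, a small perturbation of the data on any
other spacelike Cauchy surface has a development that contains a small
perturbation of these data. This proves the first statement.

For the second statement, consider the polarized Gowdy metrics
\[
g = e^{2q} (- dt^2 + dz^2) + t \left( e^{W} dx^2 + e^{-W} dy^2 \right)
\]
on $(0,\infty) \times T^3$. The vacuum equations are
\[
W_{tt} + t^{-1} W_t = W_{zz}, \qquad
q_t = - \frac{1}{4t} + \frac{t}{4} \left( W_t^2 + W_z^2 \right), \qquad
q_z = \frac{t}{2} W_t W_z.
\]
Let $Y$ be a solution of Bessel's equation of order zero with
$t Y'(t) \rightarrow 1$ as $t \rightarrow 0$. Take
\[
W = v \log t + \delta \, Y(t) \cos z,
\]
where $v \neq \pm 1$. Since $\int_{S^1} W_t W_z \, dz = 0$, we can solve for a
periodic function $q$. When $\delta = 0$ we obtain a nonflat Kasner solution. Every
nonflat diagonal Kasner solution arises this way, for suitable periods of $x$
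and $y$ and a suitable additive constant in $q$.

Let $\delta \neq 0$ be small and put $V = v + \delta \cos z$. As
$t \rightarrow 0$, we have $tW_t \rightarrow V$ and
$t q_t \rightarrow \frac14 (V^2-1)$ in $C^\infty$. The functions $W - V \log t$ and
$q - \frac14 (V^2-1) \log t$ stay bounded in $C^\infty$. On the time-$t$ slice, take
$L = t e^q$ and normalize the coordinate frame. Up to factors that are bounded in
$C^\infty$, the vector fields $E_i$ are
\[
t \, \partial_z, \qquad t^{(V-1)^2/4} \partial_x, \qquad t^{(V+1)^2/4} \partial_y.
\]
The quantities $\omega$ and $a$ are $O(t |\log t|)$ in each $C^p$-norm, and
\[
k \longrightarrow \diag \left( \frac{V^2-1}{4}, \frac{1+V}{2}, \frac{1-V}{2} \right).
\]
Thus the slices are asymptotically Kasner, with nonconstant exponents. By the first
statement, the data at any fixed time are stably singular. They converge to the
Kasner data as $\delta \rightarrow 0$.
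\end{proof}

\section{Discussion} \label{sect5}

We have shown that curvature blowup is stable for the four dimensional vacuum
equations, even though the usual Kasner asymptotics are not expected to be. The
argument needs the Kasner exponents to vary in space, so it does not give a full
neighborhood of an exact Kasner solution. It also needs bounded continued
fractions. A typical value of $u$ has unbounded entries, and the number $m$ of
derivatives that we use goes to infinity with the bound $N$. For these reasons
we do not obtain strong cosmic censorship near our solutions.

One question is what happens along the other worldlines, in particular along
those that keep meeting spikes. Another is whether there is an open set of smooth
data for which some observer must undergo infinitely many bounces. It would also be
interesting to know whether the type-I bound, which we proved along selected
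observers, holds uniformly on the slices of a constant mean curvature foliation,
as assumed in \cite{L20,L21}.

\begin{thebibliography}{99}

\bibitem{AF} S. Alexakis and G. Fournodavlos, Stable space-like singularity
formation for axi-symmetric and polarized near-Schwarzschild black hole
interiors, arXiv:2004.00692.

\bibitem{AELU} L. Andersson, H. van Elst, W. C. Lim and C. Uggla, Asymptotic
silence of generic cosmological singularities, Phys. Rev. Lett. 94 (2005).

\bibitem{B} F. B\'eguin, Aperiodic oscillatory asymptotic behavior for some
Bianchi spacetimes, Class. Quantum Grav. 27 (2010).

\bibitem{BD} F. B\'eguin and T. Dutilleul, Chaotic dynamics of spatially
homogeneous spacetimes, Comm. Math. Phys. 399 (2023).

\bibitem{Be} R. Beig, TT-tensors and conformally flat structures on
$3$-manifolds, Banach Center Publ. 41 (1997).

\bibitem{BKL} V. Belinskii, I. Khalatnikov and E. Lifshitz, Oscillatory approach
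to a singular point in the relativistic cosmology, Adv. Phys. 19 (1970).

\bibitem{BM} B. Berger and V. Moncrief, Numerical investigation of cosmological
singularities, Phys. Rev. D 48 (1993).

\bibitem{BO} F. Beyer and T. Oliynyk, Localized big bang stability for the
Einstein-scalar field equations, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy
problem in general relativity, Comm. Math. Phys. 14 (1969).

\bibitem{DL} M. Dafermos and J. Luk, The interior of dynamical vacuum black holes
I: The $C^0$-stability of the Kerr Cauchy horizon, arXiv:1710.01722.

\bibitem{DHN} T. Damour, M. Henneaux and H. Nicolai, Cosmological billiards,
Class. Quantum Grav. 20 (2003).

\bibitem{FL} G. Fournodavlos and J. Luk, Asymptotically Kasner-like
singularities, Amer. J. Math. 145 (2023).

\bibitem{FRS} G. Fournodavlos, I. Rodnianski and J. Speck, Stable big bang
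formation for Einstein's equations: the complete sub-critical regime,
J. Amer. Math. Soc. 36 (2023).

\bibitem{FS} G. Fournodavlos and J. Smulevici, The initial boundary value problem
for the Einstein equations with totally geodesic timelike boundary,
Comm. Math. Phys. 385 (2021).

\bibitem{FG} A. Franco-Grisales, Localized formation of quiescent big bang
singularities, arXiv:2604.02104.

\bibitem{I} J. Isenberg, Constant mean curvature solutions of the Einstein
constraint equations on closed manifolds, Class. Quantum Grav. 12 (1995).

\bibitem{Li} W. Li, BKL bounces outside homogeneity: Gowdy symmetric spacetimes,
arXiv:2408.12427.

\bibitem{LHWG} S. Liebscher, J. H\"arterich, K. Webster and M. Georgi, Ancient
dynamics in Bianchi models: approach to periodic cycles,
Comm. Math. Phys. 305 (2011).

\bibitem{L20} J. Lott, On the initial geometry of a vacuum cosmological
spacetime, Class. Quantum Grav. 37 (2020).

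\bibitem{L21} J. Lott, Kasner-like regions near crushing singularities,
arXiv:2008.02674.

\bibitem{M} J. Milnor, Curvatures of left invariant metrics on Lie groups,
Adv. Math. 21 (1976).

\bibitem{O} OpenAI, Generic $C^1$ future inextendibility near rotating
subextremal Kerr spacetimes, preprint (2026), github.com/openai/math.

\bibitem{OPR} H. Oude Groeniger, O. Petersen and H. Ringstr\"om, Formation of
quiescent big bang singularities, arXiv:2309.11370.

\bibitem{P} O. Petersen, The linear instability of Kasner spacetimes,
arXiv:2609.20809.

\bibitem{R00} H. Ringstr\"om, Curvature blow up in Bianchi VIII and IX vacuum
spacetimes, Class. Quantum Grav. 17 (2000).

\bibitem{R09} H. Ringstr\"om, Strong cosmic censorship in $T^3$-Gowdy spacetimes,
Ann. of Math. 170 (2009).

\bibitem{R09b} H. Ringstr\"om, {\em The Cauchy problem in general relativity},
European Mathematical Society, Z\"urich (2009).

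\bibitem{RS} I. Rodnianski and J. Speck, Stable big bang formation in near-FLRW
solutions to the Einstein-scalar field and Einstein-stiff fluid systems,
Selecta Math. 24 (2018).

\bibitem{S} W. Schmidt, On badly approximable numbers and certain games,
Trans. Amer. Math. Soc. 123 (1966).

\bibitem{UEWE} C. Uggla, H. van Elst, J. Wainwright and G. Ellis, Past attractor
in inhomogeneous cosmology, Phys. Rev. D 68 (2003).

\end{thebibliography}

\end{document}
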